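\documentclass{amsart}
\usepackage{amssymb, enumerate}

\newcommand\br{\mathbb R}
\newcommand\cF{\mathcal F}
\newcommand\cD{\mathcal D}
\newcommand\cJ{\mathcal J}
\newcommand\cK{\mathcal K}
\newcommand\cO{\mathcal O}
\newcommand\cP{\mathcal P}
\newcommand\cY{\mathcal Y}
\newcommand\SO{\mathrm{SO}}
\newcommand\n{\nabla}
\newcommand\Span{\operatorname{Span}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{remark}
\newtheorem{example}{Example}

\begin{document}

\title[Closed totally geodesic submanifolds]{Closed totally geodesic submanifolds of negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in a closed real analytic Riemannian manifold $M$ of negative curvature, all but finitely many closed totally geodesic submanifolds of dimension $k\ge2$ are locally symmetric, whatever their codimension. For $k\ne2,4,8$, all but finitely many of them lie in a larger locally symmetric totally geodesic submanifold. Hence $M$ is an arithmetic locally symmetric space as soon as it contains infinitely many closed maximal totally geodesic submanifolds of dimension $k\ne 2,4,8$. If maximality is only required among closed submanifolds, we reach this conclusion when the codimension is less than a Radon--Hurwitz number, for instance when $k\ge2\log_2\dim M+3$. The case of hypersurfaces is due to Filip, Fisher and Lowe, who conjectured an extension to higher codimension.
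\end{abstract}

\maketitle

\section{Introduction}

A Riemannian manifold with many totally geodesic submanifolds is expected to be very special. The model statement is Cartan's axiom of planes, which characterises the spaces of constant curvature. In a homogeneous space a single hypersurface suffices. Nikolayevsky \cite{Nik} proved that a simply connected homogeneous space with a totally geodesic hypersurface either splits off a factor of constant curvature, or is a warped or twisted product of an explicit type. His proof moves the normal of the hypersurface by isometries, and shows that the resulting directions span an integrable distribution on which the sectional curvature is constant.

On a compact manifold, the recurrence of the geodesic flow can take over the role of the isometry group. A closed real or complex hyperbolic manifold with infinitely many closed totally geodesic submanifolds of dimension at least two, maximal among the closed ones, is arithmetic \cite{BFMS1, BFMS2, MM}. In variable curvature, Filip, Fisher and Lowe \cite{FFL} proved that a closed analytic negatively curved manifold of dimension at least three with infinitely many closed totally geodesic \emph{hypersurfaces} has constant curvature. They conjectured that in higher codimension, infinitely many maximal closed totally geodesic submanifolds force local symmetry. Related rigidity theorems were obtained for hypersurfaces in \cite{Low} and for submanifolds of products in \cite{Han}.

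This paper treats arbitrary codimension. Our main result is the following.

\begin{theorem}\label{t:main}
Let $M$ be a closed, connected, real analytic Riemannian manifold of dimension $n$ and of negative sectional curvature. With finitely many exceptions, every closed totally geodesic submanifold $L\subset M$ of dimension $k$, $2\le k<n$, has the following properties.
\begin{enumerate}[{\rm (a)}]
\item $L$ is \textbf{locally symmetric}.
\item If $k\ne2,4,8$, then $L$ is contained in a \textbf{larger locally symmetric} totally geodesic submanifold \emph{(}possibly $M$ itself\emph{)}.
\end{enumerate}
\end{theorem}

Totally geodesic submanifolds are assumed to be complete, connected and immersed. We identify each of them with the set of its tangent spaces, so that coverings are not counted separately. \emph{Closed} means compact, and \emph{larger} means of greater dimension. As in \cite{BO}, a proper totally geodesic submanifold is \emph{maximal} if it lies in no larger proper one.

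For a maximal $L$, property (b) says that $M$ is locally symmetric. Combining this with the arithmeticity theorems of \cite{BFMS1, BFMS2} for real and complex hyperbolic manifolds, and of \cite{Cor, GS} for the other spaces of rank one, we obtain the following.

\begin{corollary*}
If $M$ contains infinitely many closed maximal totally geodesic submanifolds of dimension $k\ge3$, $k\ne4,8$, then $M$ is locally symmetric and arithmetic.
\end{corollary*}

\begin{example}
The exceptions in Theorem~\ref{t:main} cannot be avoided. Take a closed hyperbolic manifold with an isometric involution whose fixed set has a component of dimension $k\ge2$. A small invariant analytic perturbation of the metric keeps this component totally geodesic, and can destroy its local symmetry. Nor can the curvature assumption be dropped, as is shown by the products $T^m\times M_2$ with a flat torus, $m \ge 2$, which are of the first type in \cite{Nik}.
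\end{example}

\begin{example}\label{ex:hopf}
In the complex, quaternionic or Cayley hyperbolic space, every tangent vector belongs to exactly one line over the corresponding algebra. These lines are totally geodesic of dimension $2$, $4$ or $8$, and they cut out the Hopf fibration on each unit tangent sphere. We shall prove that a family of closed submanifolds which cannot be rotated about their geodesics always produces an analogue of the Hopf bundle. This is how the three dimensions enter Theorem~\ref{t:main}.
\end{example}

The arithmeticity theorems use a weaker notion of maximality: $L$ is only required to lie in no larger proper \emph{closed} totally geodesic submanifold. The two notions differ, since in a real hyperbolic manifold only hypersurfaces are maximal in the first sense. For the weaker notion we need to know that the submanifold in (b) is closed. Let $\delta(m)$ be the number of integers $s$ with $0<s\le m$ and $s\equiv0,1,2,4 \pmod 8$.

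\begin{theorem}\label{t:closed}
Under the assumptions of Theorem~\ref{t:main}, suppose that $3 \le k<n$ and
\begin{equation}\label{eq:rh}
n-k<2^{\delta(k-2)}.
\end{equation}
Then there is a finite collection of closed, locally symmetric, totally geodesic submanifolds of dimensions greater than $k$ which contain all but finitely many closed totally geodesic submanifolds of dimension $k$. In particular, if infinitely many of the latter lie in no larger proper closed totally geodesic submanifold, then $M$ is locally symmetric and arithmetic.
\end{theorem}

Since $2^{\delta(m)}\ge m+1$ and $\delta(m)\ge(m-1)/2$, inequality \eqref{eq:rh} holds whenever $k>(n+1)/2$ or $k\ge2\log_2n+3$. We do not prove the conjecture in full. All our results need analyticity. Outside the range \eqref{eq:rh} we need maximality in the first sense, and for $k=2,4,8$ we then only obtain assertion (a).

As in \cite{FFL}, we begin by placing the submanifolds in an analytic family. In codimension one, the geodesics lying in the members of the family fill the unit tangent bundle. This fails in general, and we proceed differently. Several steps have precedents. Lemma~\ref{l:split} is in the spirit of \cite{Zeg}. Lemma~\ref{l:escape} is a substitute for the non-concentration arguments of \cite{MS}. The bundle $D_1$ below plays the part of the distribution $D$ of \cite{Nik}, and brackets of directions with exact expansion rates were used in \cite{Ham, CNS}. Radon--Hurwitz bounds arise in a similar way in \cite{Fer, OT}.

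\section{Proofs}

Let $M$ be as in Theorem~\ref{t:main}, and fix $k$. Denote by $SM$ the unit tangent bundle, by $\varphi_t$ the geodesic flow and by $X$ its generator. Let $R_v=R(\cdot,v)v$ be the Jacobi operator, which is negative definite on $v^\perp$.

Let $\cF$ be the bundle of orthonormal frames $z=(e_1,\dots,e_n)$. Put $\pi(z)=e_1$ and $P(z)=\Span(e_1,\dots,e_k)$. The frame flow $\Phi_t$ translates $z$ in parallel along the geodesic of $e_1$. Let $K=\SO(k)\times\SO(n-k)$, and let $G$ be the group of analytic diffeomorphisms of $\cF$ generated by $K$ and the $\Phi_t$. If $P(z)$ is tangent to a totally geodesic submanifold $L$, then the orbit $Gz$ is a component of the bundle of frames adapted to $L$. We denote it by $\hat L$ and call it a \emph{leaf}. If $L$ is closed, then $\hat L$ is compact and its natural volume is $G$-invariant. We view the universal cover $\tilde L$ as a submanifold of $\tilde M$.

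There is a continuous $\Phi_t$-invariant decomposition
\[
T\cF=E^s\oplus E^c\oplus E^u,\qquad E^c=d\pi^{-1}(\br X).
\]
The flow contracts $E^s$ and expands $E^u$ uniformly, and it is isometric on $E^c$. The bundles $E^s$ and $E^u$ are tangent to continuous foliations whose leaves project diffeomorphically onto the strong stable and unstable manifolds of $\varphi_t$ \cite{BP}. The element $\iota=\operatorname{diag}(-1,-1,1,\dots,1)\in K$ conjugates $\Phi_t$ to $\Phi_{-t}$, so it interchanges $E^s$ and $E^u$. We call a subspace of $T_z\cF$ \emph{split} if it is the sum of its intersections with $E^s$, $E^c$ and $E^u$. The dimensions of the three intersections form its \emph{type}.

\begin{lemma}\label{l:split}
The split subspaces form a closed set, on which the type is locally constant. For any subspace $W\subset T_z\cF$, every limit point of $d\Phi_tW$ as $t\to+\infty$ is split.
\end{lemma}

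\begin{proof}
The first claim follows by passing to the limit in each summand. For the second, write $W=W_1\oplus W_2\oplus W_3$, where $W_1=W\cap E^s$ and $W_1\oplus W_2=W\cap(E^s\oplus E^c)$. Then $W_2$ is the graph of a map from a subspace of $E^c$ to $E^s$, and $W_3$ is the graph of a map from a subspace of $E^u$ to $E^s\oplus E^c$. Under $d\Phi_t$ the norms of both maps tend to zero.
\end{proof}

In particular, by Poincar\'e recurrence, every continuous $\Phi_t$-invariant subbundle of $T\cF$ over a compact leaf is split.

Let $L_1,L_2,\dots$ be distinct closed totally geodesic submanifolds of dimension $k$. The ring $\cO$ of analytic functions on the compact manifold $\cF$ is Noetherian \cite{Fr}. We can therefore pass to a subsequence for which the ideal $I$ of functions vanishing on all the $\hat L_i$ is as large as possible. Then a function $f\notin I$ vanishes identically on only finitely many $\hat L_i$. Further passage to subsequences does not change $I$. As the $\hat L_i$ are connected, $I$ is prime.

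Let $Z$ be the zero set of $I$. Let $Z_0\subset Z$ be the set where the differentials $df$, $f\in I$, span a space of the largest dimension, say $r$. We call a subset of $Z$ \emph{generic} if it contains $Z\cap\{f\ne0\}$ for some $f\notin I$. Such a set contains an open dense subset of $\hat L_i$ for all but finitely many $i$.

\begin{lemma}\label{l:family}
After discarding finitely many $L_i$, we have:
\begin{enumerate}[{\rm 1.}]
\item $Z$ is $G$-invariant, and $P(z)$ is tangent to a totally geodesic submanifold for every $z\in Z$.
\item $Z_0$ is a $G$-invariant analytic submanifold, open in $Z$, with finitely many components. Near each point, $TZ_0$ is spanned by global analytic vector fields. Moreover, $\hat L_i\subset Z_0$ and $\dim\hat L_i<\dim Z_0$.
\item Along $\hat L_i$, the bundle $TZ_0$ is split, of a type $(d,c,d)$ independent of $i$, and the restriction of $\pi$ to $Z_0$ has maximal rank.
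\end{enumerate}
\end{lemma}

\begin{proof}
1. The ideal $I$ is $G$-invariant. The condition that $P(z)$ be invariant under the curvature tensor is analytic and holds on the $\hat L_i$, so it holds on $Z$. Thus for $z\in Z$, all parallel translates of $P(z)$ along geodesics tangent to it are curvature-invariant. By Cartan's criterion \cite{BCO}, $\exp P(z)$ is totally geodesic.

2. Choose $f_1,\dots,f_r\in I$ with independent differentials at $z\in Z_0$. Since $\cF$ is analytically parallelisable, Cramer's rule gives global analytic vector fields which annihilate the $f_j$ and span their common kernel near $z$. The derivative of $g\in I$ along such a field is an $(r+1)$-minor of $(df_1,\dots,df_r,dg)$, so it belongs to $I$. Hence the restriction of $g$ to the manifold $\{f_1=\dots=f_r=0\}$ vanishes to infinite order at $z$. It follows that $Z$ coincides with this manifold near $z$.

The set $Z_0$ is semianalytic, so it has finitely many components \cite{BM}. It is generic and $G$-invariant, so it contains almost all the $\hat L_i$. If the dimensions were equal, each of them would be a component.

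3. Splitting follows from Lemma~\ref{l:split}. The type is constant on $\hat L_i$, and is symmetric because of $\iota$. The rank of $\pi$ along $\hat L_i$ is $\dim Z_0-c+1$. By assertion 2, the maximal rank is attained on a generic set, and this set meets almost all the $\hat L_i$.
\end{proof}

We call a field of subspaces of $T\cF$ or of $\pi^*TSM$ \emph{rational} if on a generic set it is spanned by finitely many global analytic sections. Both bundles are trivial, so we can do linear algebra over the field of fractions of $\cO/I$. It shows that a rational field has constant rank on a generic set, and that sums, intersections, images and preimages of rational fields are rational. So is the solution space of any system of linear equations with coefficients in $\cO$. The bundle $TZ_0$ is rational, as is the span of the brackets of two of its rational subbundles. Finally, an inclusion between rational fields amounts to the vanishing of minors. Hence it holds on a generic set if it holds on a dense subset of $\hat L_i$ for infinitely many $i$.

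Let $z\in\hat L\subset Z_0$. A curve in $Z_0$ through $z$ defines a variation of $\tilde L$ through totally geodesic submanifolds. Taking the normal part of the variation field, we identify $T_zZ_0/T_z\hat L$ with a space $\cJ$ of normal vector fields along $\tilde L$. By $G$-invariance, $\cJ$ does not depend on the choice of $z$ over $\tilde L$. Every $J\in\cJ$ is a Jacobi field along each geodesic of $\tilde L$, and is determined by $J$ and $\n J$ at one point. The image of $T_zZ_0\cap E^c$ is the subspace $\cJ^0(v)$ of fields vanishing along the geodesic of $v=\pi(z)$. For $L=L_i$, the dimension of $\cJ^0(v)$ depends neither on $v$ nor on $i$.

\begin{lemma}\label{l:isom}
A smooth path in $B=Z_0/K$ determines an isometry between the universal covers of the totally geodesic submanifolds at its endpoints. This isometry depends continuously on the path.
\end{lemma}

\begin{proof}
The path gives a one-parameter family of totally geodesic submanifolds. For a short time we can parametrise small pieces of them in such a way that the variation field is normal. The induced metric is then constant, since its derivative is given by the second fundamental form. A local isometry between complete, simply connected analytic manifolds extends uniquely to a global one \cite[VI, \S6]{KN}. It remains to compose these isometries along the path.
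\end{proof}

We shall also use a theorem of Eberlein \cite{Eb2}: if the universal cover of a closed negatively curved manifold has a non-discrete isometry group, then it is a symmetric space.

\begin{proof}[Proof of Theorem~\ref{t:main}]
It suffices to show that in every sequence $L_i$ as above, some member has properties (a) and (b). There are two cases.

\medskip
\underline{Case 1.} Suppose that $\cJ^0(v)=0$, so that $TZ_0\cap E^c=T\hat L_i\cap E^c$ along each $\hat L_i$. We shall prove that $k\in\{2,4,8\}$ and that (a) holds. The first step is to keep the leaves away from the singularities of $Z$.

\begin{lemma}\label{l:escape}
Every weak limit $\mu$ of the normalised volumes $\mu_i$ of the $\hat L_i$ satisfies $\mu(Z_0)=1$.
\end{lemma}

\begin{proof}
Suppose not. Among the compact $G$-invariant subanalytic subsets of $Z\setminus Z_0$ of positive measure, choose one, $\Sigma$, of the least dimension. Let $S$ be the set of points near which $\Sigma$ is an analytic submanifold of dimension $\dim\Sigma$ and the pair $(Z_0,\Sigma)$ satisfies Whitney's conditions. Then $\Sigma\setminus S$ is compact, $G$-invariant, subanalytic and of smaller dimension \cite{BM, Ver}. Hence $\mu(S)>0$.

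Blow up the manifold $\cF\setminus(\Sigma\setminus S)$ along $S$, replacing each $z\in S$ by the sphere of rays $\nu$ in $T_z\cF/T_zS$. Pull back the Grassmann bundle of $T\cF$ to the blow-up. The group $G$ acts on the resulting space, whose projection to $\cF\setminus(\Sigma\setminus S)$ is proper. Lift the $\mu_i$ to this space by $z\mapsto T_zZ_0$. A subsequence converges vaguely to a finite $G$-invariant measure, which projects to the restriction of $\mu$. Let $C$ be the support of its part lying over $S$. Then $C$ is non-empty and $G$-invariant, and the $\Phi_t$-recurrent points are dense in it.

A point of $C$ is a triple $(z,\nu,\tau)$, where $\tau$ is a limit of tangent spaces to $Z_0$ at points of the $\hat L_i$. Whitney's conditions say that $T_zS+\br\nu\subset\tau$. By Lemma~\ref{l:split}, $\tau$ is split of type $(d,c,d)$. By the assumption of Case 1, $\tau\cap E^c$ is therefore tangent to the leaf through $z$, and so lies in $T_zS$.

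Again by Lemma~\ref{l:split}, both $T_zS$ and $T_zS+\br\nu$ are split at the recurrent points, hence everywhere on $C$. The extra dimension of the second space cannot be in $E^c$. So it is in $E^s$ or in $E^u$, and this alternative is locally constant on $C$. It is then constant on the orbits of the connected group $K$. But $\iota\in K$ interchanges the two possibilities, a contradiction.
\end{proof}

Let $K'=\SO(k-1)\times\SO(n-k)$, $Y=Z/K'$ and $Y_0=Z_0/K'$. The flow $\Phi_t$ and its invariant foliations descend to $\cF/K'$. The projection $Y_0\to B$ is the unit sphere bundle of the oriented vector bundle $\cP$ with fibres $P(z)$.

\begin{lemma}\label{l:null}
For some $i$, a fibre of $Y_0\to B$ lying in $\Lambda_i=\hat L_i/K'$ is null-homotopic in $Y_0$.
\end{lemma}

\begin{proof}
Along $\Lambda_i$, the bundle $TY_0$ is split of type $(d,1,d)$. So $\Lambda_i$ is a compact hyperbolic set of the flow on the manifold $Y_0$. For $y\in\Lambda_i$, let $W^u(y)$ and $W^{cs}(y)$ be its strong unstable and weak stable manifolds in $Y_0$. They have complementary dimensions $d$ and $d+1$, meet transversally whenever they meet, and depend continuously on $y$ in the $C^1$ topology on compact parts. A point of $Y$ whose orbit is asymptotic to $\Lambda_i$ lies in $Y_0$, since $Y_0$ is open in $Y$ and invariant. Hence $W^u(y)$ and $W^{cs}(y)$ are the intersections of the compact set $Y$ with the corresponding leaves in $\cF/K'$. In particular, they are complete.

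By Lemma~\ref{l:escape}, after passing to a subsequence we can choose $y_i\in\Lambda_i$ converging to a point $y_\infty\in Y_0$. As the geodesic flow of a closed negatively curved manifold is transitive, we may assume that the forward orbit of $y_i$ is dense in $\Lambda_i$. The space $T_{y_\infty}Y_0$ is split of type $(d,1,d)$. Near $y_\infty$, the tangent spaces of $W^u(y_i)$ lie in $E^u\cap TY_0$, so they are close to $E^u\cap T_{y_\infty}Y_0$. By completeness, in a chart of $Y_0$ the manifold $W^u(y_i)$ contains a graph of small slope over a disc of fixed radius in that subspace. The same is true of $W^{cs}(y_j)$ and the complementary subspace. Hence $W^u(y_i)$ meets $W^{cs}(y_j)$ for some large $i\ne j$.

Lift this configuration to the bundles over $\tilde M$, keeping the notation. Let $F\simeq S^{k-1}$ be the fibre through $y_i$, and let $\xi\in\partial\tilde M$ be the forward endpoint of the geodesic of $y_j$. Then $\xi\notin\partial\tilde L_i$. Indeed, otherwise the density of the forward orbit would give $SL_j\subset SL_i$, and so $L_j=L_i$.

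For $y\in F$, let $a(y)$ be the unique point of the ambient strong unstable leaf of $y$ whose geodesic ends at $\xi$. Let $b(y)$ be the unique point of the ambient weak stable leaf of $y_j$ which has the same projection to $S\tilde M$ as $a(y)$. Both maps are continuous, so the set
\[
A=\{y\in F\,:\,a(y)=b(y)\in Y\}
\]
is closed. It consists of those $y$ for which $W^u(y)$ meets $W^{cs}(y_j)$. Thus it contains $y_i$, and it is open by transversality. As $F$ is connected, $A=F$.

For large $t$, the map $\Phi_{-t}\circ a$ is uniformly close to the restriction of $\Phi_{-t}$ to $F$, whose image lies in the compact set $\Lambda_i$. So $a$ is homotopic in $Y_0$ to the inclusion of $F$. On the other hand, $a=b$ takes values in $W^{cs}(y_j)$, which over $\tilde M$ is diffeomorphic to $\br^{d+1}$.
\end{proof}

By Lemma~\ref{l:null}, the boundary homomorphism $\pi_k(B)\to\pi_{k-1}(S^{k-1})$ is surjective. So there is a map $f:S^k\to B$, based at a point of $L_i$, such that $f^*\cP$ has Euler number $1$. A vector bundle over $S^k$ with $w_k\ne0$ exists only for $k=1,2,4,8$ \cite[Theorem~1]{Mil}. Hence $k\in\{2,4,8\}$, and there is nothing to prove in (b).

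Suppose that $\tilde L_i$ has a discrete isometry group. Then the isometry in Lemma~\ref{l:isom} depends only on the homotopy class of the path. As $S^k$ is simply connected, we obtain a continuous family of isometries from the universal covers of the submanifolds through the points of $f(S^k)$ onto $\tilde L_i$. Their differentials at the base points identify $f^*\cP$ with the pull-back of $T\tilde L_i$ under a map $S^k\to\tilde L_i$. This pull-back is trivial, a contradiction. Eberlein's theorem now gives (a).

\medskip
\underline{Case 2.} Suppose that $\cJ^0(v)\ne0$. For $J,J'\in\cJ$, consider the one-form
\[
\theta(w)=\langle\n_wJ,J'\rangle-\langle J,\n_wJ'\rangle
\]
on $\tilde L_i$. By the Jacobi equation it is constant on the velocity of every geodesic, so it is dual to a Killing field. Choose $x\in\tilde L_i$ where the space $N_x=\{J(x):J\in\cJ\}$ has the largest dimension. Near $x$, these spaces form a vector bundle $N$. Take a non-zero $J\in\cJ$ vanishing along a geodesic through $x$. Then $\n_wJ\ne0$ for some $w\in T_x\tilde L_i$. Moreover $\n_wJ\in N_x$, because $J$ is a section of $N$ which vanishes at $x$. Choosing $J'$ with $J'(x)=\n_wJ$, we get $\theta\ne0$. By Eberlein's theorem, $L_i$ is locally symmetric, which is (a).

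We may assume that all the $\hat L_i$ lie in one component of $Z_0$. By Lemma~\ref{l:isom}, the totally geodesic submanifolds in this component are all covered by the same symmetric space of rank one. Scale the metric so that its largest sectional curvature is $-1$.

For $w\perp v$, let $w^H,w^V\in T_vSM$ be the horizontal and vertical lifts, and put $w_j^\pm=w^H\pm jw^V$. Let $w(t)$ be the parallel translate of $w$ along the geodesic of $v$. If $R_{\varphi_tv}w(t)=-j^2w(t)$ for all $t$, then the Jacobi equation gives
\begin{equation}\label{eq:flow}
d\varphi_t\,w_j^\pm=e^{\pm jt}\,w(t)_j^\pm .
\end{equation}
The next lemma is local.

\begin{lemma}\label{l:bracket}
Let $\cY\subset SM$ be an analytic submanifold, and let $D_1\subset v^\perp$ be a vector bundle over $\cY$ such that $\cD_1=\br X\oplus D_1^H\oplus D_1^V$ is tangent to $\cY$. Suppose that $D_1$ is parallel along geodesics, that $R_v=-1$ on $D_1$, and that
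\begin{equation}\label{eq:base}
[a_1^+,b_1^-]\in\cD_1\quad\text{for all sections $a,b$ of $D_1$.}
\end{equation}
Suppose also that the distributions $\cD_{j+1}=\cD_j+[\cD_1,\cD_j]$ have constant ranks. Then each integral manifold of $\cD=\bigcup_j\cD_j$ is locally an open subset of $SL'$, where $L'$ is a locally symmetric totally geodesic submanifold whose tangent spaces contain $D_1$.
\end{lemma}

\begin{proof}
We construct by induction mutually orthogonal bundles $D_j\subset v^\perp$, parallel along geodesics, with the following properties:
\begin{enumerate}[(i)]
\item $R_v=-j^2$ on $D_j$;
\item $\cD_j=\br X\oplus(D_1\oplus\dots\oplus D_j)^H\oplus(D_1\oplus\dots\oplus D_j)^V$;
\item $[a_1^\pm,b_j^\mp]\in\cD_j$ for all sections $a$ of $D_1$ and $b$ of $D_j$.
\end{enumerate}
For $j=1$ these are our assumptions. Suppose that $D_1,\dots,D_j$ have been constructed, and take $a,b$ as in (iii). Let $\alpha,\alpha',\beta,\beta'$ be the components orthogonal to $\br v\oplus D_1\oplus\dots\oplus D_j$ of the covariant derivatives $\n_{a^V}b$, $\n_{b^V}a$, $\n_{a^H}b$, $\n_{b^H}a$, respectively. Modulo $\cD_j$, the standard formulas for the brackets of lifts read
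\[
[a^V,b^V]\equiv(\alpha-\alpha')^V,\qquad
[a^H,b^V]\equiv\beta^V-\alpha'^H,\qquad
[a^V,b^H]\equiv\alpha^H-\beta'^V,
\]
and the horizontal part of $[a^H,b^H]$ is $(\beta-\beta')^H$. Adding and subtracting the two relations in (iii), we find
\[
[a^H,b^H]\equiv j[a^V,b^V],\qquad[a^V,b^H]\equiv j[a^H,b^V].
\]
The first relation gives $\beta=\beta'$. The second gives $\beta'=-j\beta$ and $\alpha=-j\alpha'$. Hence $\beta=\beta'=0$. Writing $w=w(a,b)=-\alpha'$, we obtain
\begin{equation}\label{eq:next}
[a_1^\pm,b_j^\pm]\equiv\pm2j\,w_{j+1}^\pm\pmod{\cD_j}.
\end{equation}
In particular, $w(a,b)$ is tensorial in $a$ and $b$. Let $D_{j+1}$ be the span of the vectors $w(a,b)$. We have $[X,\cD_j]\subset\cD_j$ by \eqref{eq:flow}, so (iii) and \eqref{eq:next} give (ii) for $j+1$.

Put $w_t=w(a(t),b(t))$, where $a(t)$ and $b(t)$ are parallel along a geodesic. Let $J$ be the Jacobi field with $J(0)=w_0$ and $J'(0)=(j+1)w_0$. It stays orthogonal to $D_1\oplus\dots\oplus D_j$, because this bundle is parallel and $R_v$-invariant. Applying $d\varphi_t$ to \eqref{eq:next} and using \eqref{eq:flow}, we get
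\[
J(t)=e^{(j+1)t}w_t,\qquad J'(t)=(j+1)J(t).
\]
So $w_t$ is parallel, and it is an eigenvector of the Jacobi operator with the eigenvalue $-(j+1)^2$. This proves that $D_{j+1}$ is parallel and satisfies (i).

Finally, let $a'$ be another section of $D_1$. By the Jacobi identity, \eqref{eq:base} and (iii),
\[
[a'^-_1,[a_1^+,b_j^+]]=[[a'^-_1,a_1^+],b_j^+]+[a_1^+,[a'^-_1,b_j^+]]\in[\cD_1,\cD_j]\subset\cD_{j+1}.
\]
The same holds with the signs reversed. In view of \eqref{eq:next}, this is (iii) for $j+1$, and the induction is complete.

The sequence $\cD_j$ stabilises, and $\cD$ is integrable. Let $D=\bigoplus_jD_j$ have rank $m$. By (ii), a small piece of an integral manifold has dimension $2m+1$ and projects with constant rank onto a submanifold $L'\subset M$ with tangent spaces $\br v\oplus D$. It is therefore an open subset of $SL'$, and it is tangent to $X$. The second fundamental form of $L'$ thus vanishes on $(v,v)$ for an open set of unit vectors $v$ at each point. So $L'$ is totally geodesic, and by analyticity it extends to a complete totally geodesic submanifold. For the same vectors $v$, property (i) gives $(\n_vR)(\cdot,v)v=0$ on $TL'$. This polynomial identity then holds for all $v\in TL'$, which implies that $L'$ is locally symmetric \cite[2.35]{Bes}.
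\end{proof}

For $z\in Z_0$ and $v=\pi(z)$, define
\[
D_1(z)=\{w\perp v\,:\,w^H,w^V\in d\pi(T_zZ_0),\ \ R_{\varphi_tv}w(t)=-w(t)\text{ for all }t\}.
\]
By analyticity, the last condition is a system of linear equations involving the derivatives of the curvature tensor. So $D_1$ is rational. By \eqref{eq:flow}, it is parallel along the orbits of $\Phi_t$. Let $Z_1$ be the interior of the set where $\pi$ and $D_1$ have their generic ranks. It is generic and $\Phi_t$-invariant. A small neighbourhood of a point of $Z_1$ projects onto a submanifold $\cY\subset SM$, and $D_1$ descends to a bundle over $\cY$.

To verify \eqref{eq:base}, consider the tensor $\sigma(a,b)=[a_1^+,b_1^-]\bmod\cD_1$, defined at every point of $Z_1$. By \eqref{eq:flow},
\[
d\varphi_t\,\sigma(a,b)=\sigma(a(t),b(t)).
\]
We may regard $\sigma(a,b)$ as a Jacobi field orthogonal to $v$ and to $D_1$. If $z\in Z_1$ is recurrent in both time directions, then this field is bounded along sequences $t\to+\infty$ and $t\to-\infty$. As the curvature is negative, it is zero. Such points are dense in almost all the $\hat L_i$. The preimages in $TZ_0$ of the distributions in \eqref{eq:base} and of all the $\cD_j$ are rational. It follows that on a generic set, $\sigma=0$ and the $\cD_j$ have constant ranks.

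Choose $z\in\hat L_i$ in the interior of this set, and let $L'$ be the submanifold through $v=\pi(z)$ given by Lemma~\ref{l:bracket}. Let $z'\in Z_0$ be close to $z$, with $\pi(z')=v$. The submanifold tangent to $P(z')$ is locally symmetric, and its unit tangent bundle locally lies in $\cY$. So the $(-1)$-eigenspace of $R_v$ on $P(z')$ is contained in $D_1$. In a symmetric space of rank one with the largest curvature $-1$, this eigenspace and $v$ generate the whole tangent space under the curvature tensor. Therefore
\begin{equation}\label{eq:contain}
P(z')\subset TL'.
\end{equation}
Taking $z'=z$, we get $L_i\subset L'$. Since $\pi$ has constant rank near $z$ and $\cJ^0(v)\ne0$, we can also choose $z'$ with $P(z')\ne P(z)$. Hence $\dim L'>k$, which proves (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:closed}]
A closed totally geodesic submanifold is determined by the limit set of a finitely generated subgroup of $\pi_1(M)$, so there are only countably many of them. List the locally symmetric ones of dimension greater than $k$. If the theorem were false, we could choose distinct $L_i$ such that $L_i$ lies in none of the first $i$ members of the list. It is therefore enough to show that in every sequence $L_i$ as above, infinitely many terms lie in one member of the list.

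Fix $L=L_i$. Let $\cK\subset\cJ$ be the span of the subspaces $\cJ^0(v)$, $v\in S\tilde L$, and put $Q=\cJ/\cK$. We claim that $Q=0$.

The subspace $\cK$ is invariant under $\pi_1(L)$. So its preimage in $TZ_0$ is a $\Phi_t$-invariant subbundle over $\hat L$, and it is split by Lemma~\ref{l:split}. As this subbundle contains $TZ_0\cap E^c$, for each $v\in S\tilde L$ we obtain a decomposition $Q=Q^s(v)\oplus Q^u(v)$, which is continuous in $v$. Here $Q^s(v)=Q^u(-v)$ is the image of the set of those $J\in\cJ$ for which $|J|+|\n J|$ is bounded along the ray of $v$. Since $L$ is compact, the norms $|J|+|\n J|$ on $\cJ$ at points a bounded distance apart are uniformly comparable. Hence $Q^s(v)$ depends only on the endpoint $\xi\in\partial\tilde L$ of the ray. Denote it by $Q_\xi$. Then
\[
Q=Q_\xi\oplus Q_\eta\quad\text{whenever }\xi\ne\eta .
\]
All these subspaces have the same dimension $e$. The stable part of $\cJ$ embeds in the space of stable Jacobi fields along a geodesic which are normal to $L$, so $e\le n-k$.

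Suppose that $e>0$. Fix $\eta\in\partial\tilde L$ and identify $\partial\tilde L\setminus\{\eta\}$ with $\br^{k-1}$. For $x\in\br^{k-1}$, the subspace $Q_x$ is the graph of a linear map $h(x):Q_0\to Q_\eta$, and $h(x)-h(x')$ is invertible for $x\ne x'$. So $x\mapsto h(x)-h(-x)$ is an odd continuous map from $S^{k-2}$ to the invertible $e\times e$ matrices. It trivialises the sum of $e$ copies of the tautological line bundle over $\br P^{k-2}$. By \cite[Theorem~7.4]{Ad}, the class of this line bundle in $\widetilde{KO}(\br P^{k-2})$ has order $2^{\delta(k-2)}$. Thus $2^{\delta(k-2)}$ divides $e$, contrary to \eqref{eq:rh}. This proves the claim.

Since $\cK=\cJ\ne0$, we are in Case 2. For infinitely many $i$, let $z$, $v$, $\cY$ and $L'$ be as at the end of that case. The vectors $v'\in S\tilde L$ close to $v$ lie in the same integral manifold of $\cD$, so they give the same $L'$. By \eqref{eq:contain}, the fields in $\cJ^0(v')$ are tangent to $L'$. These subspaces have constant dimension and depend analytically on $v'$, so they already span $\cK=\cJ$. Hence $T_v\cY\subset T_vSL'$, and $\cY$ coincides with $SL'$ near $v$.

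It remains to show that $L'$ is closed, and that only finitely many such $L'$ occur. By Lemma~\ref{l:family}, the closure $\Omega$ of $\pi(Z_0)$ is a compact subanalytic set of dimension $\dim\cY=\dim SL'$. It therefore has finite volume in this dimension. The map $SL'\to SM$ is an isometric immersion for the Sasaki metrics, and it is injective outside a null set. Let $O\subset SL'$ be the union of the geodesic orbits through a small neighbourhood of $v$. Then $O$ is open, invariant and mapped into $\Omega$, so it has finite volume.

By Poincar\'e recurrence, the limit set of $\pi_1(L')$ has non-empty interior, so it is the whole of $\partial\tilde L'$. The geodesic flow of $L'$ is then topologically transitive \cite{Eb1}, and $O$ is dense in $SL'$. Thus $SL'$ is mapped into $\Omega$, and $L'$ has finite volume. Its injectivity radius is at least that of $M$, so $L'$ is closed and its volume is bounded below in terms of $M$ alone. The unit tangent bundles of distinct $L'$ meet in null sets. Hence $\Omega$ contains only finitely many of them, and one $L'$ contains infinitely many $L_i$.

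The last assertion of the theorem follows, with arithmeticity obtained as in the Corollary.
\end{proof}

To replace \eqref{eq:rh} by the condition $k\ge9$, one would like to apply Lemma~\ref{l:null} to the family of submanifolds $L'$. The proof of that lemma uses the compactness of a leaf, and we have not been able to remove this assumption.

\end{document}
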